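\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\BA}{\mathbb{A}}\newcommand{\BC}{\mathbb{C}}\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BR}{\mathbb{R}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\St}{\mathrm{St}}\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\ns}{\mathrm{ns}}\newcommand{\spl}{\mathrm{sp}}
\newcommand{\ov}{\overline}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{The Gaussian fourth moment of newforms on Cartan modular curves}
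\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic newform of fixed weight and level $p^2$ without complex multiplication, and let $f^{\ns}$ be the corresponding eigenform on the non-split Cartan curve of level $p$. We prove that the mean of the fourth moments of $f$ and $f^{\ns}$ tends to $2$ as the prime $p$ tends to infinity. This is the value predicted by the random wave conjecture. The result is unconditional and involves no average over $f$ or $p$. It comes from an explicit formula for the sum of the two moments.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the fourth moment of a single newform of large level. The problem originates in Berry's random wave model \cite{Ber77}, according to which the values of an eigenform should become Gaussian when one of its parameters grows. Fix an even integer $k\geq 2$ and let $\CH$ be the upper half plane. For a congruence subgroup $\Gamma$ and $h\in S_k(\Gamma)$, put
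\[\|h\|_r^r=\frac{1}{\mathrm{vol}(\Gamma\backslash\CH)}\int_{\Gamma\backslash\CH}\left|y^{k/2}h(z)\right|^r\frac{dx\,dy}{y^2}.\]
We normalize all eigenforms by $\|h\|_2=1$. A standard complex Gaussian has fourth absolute moment $2$, and Blomer, Khan and Young \cite{BKY13} conjectured this limit for eigenforms of large weight. In the level aspect the prediction reads as follows.

\begin{conj}\label{conj}
If $f\in S_k(\Gamma_0(N))$ is a newform, then $\|f\|_4^4\to 2$ as $N\to\infty$.
\end{conj}

For prime level, Blomer \cite{Blo13} proved the bound $N^\varepsilon$ on average over $f$, and Buttcane and Khan \cite{BK15} gave a non-trivial bound for individual forms. Sharp results for individual forms have recently been obtained in two other aspects.

\begin{thm}[Ki \cite{Ki23}, Zhu \cite{Zhu26}, Fischer \cite{Fis26}]\
\begin{enumerate}
\item[1.] A Hecke--Maass cusp form $g$ of level one with spectral parameter $t$ satisfies $\|g\|_4\ll_\varepsilon t^\varepsilon$. In fact $\|g\|_4^4\to 3$ as $t\to\infty$.
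\item[2.] If $p$ is a fixed odd prime, a newform $f\in S_k(\Gamma_0(p^n))$ satisfies $\|f\|_4\ll_{k,p,\varepsilon}p^{n\varepsilon}$.
\end{enumerate}
\end{thm}

These proofs exploit the oscillation of a real or $p$-adic Bessel function. Fischer's bound loses a power of $p$, so it gives no information at level $p^2$ with $p\to\infty$. We know of no asymptotic formula, or even a bound $O(1)$, in the literature for a general form of that level. This is the case we study.

The map $z\mapsto pz$ identifies $X_0(p^2)$ with the modular curve attached to a split Cartan subgroup of $\GL_2(\BF_p)$. There is one other conjugacy class of Cartan subgroups. Let $\Gamma_{\ns}(p)\subset\SL_2(\BZ)$ be the inverse image of a non-split one. For each newform $f\in S_k(\Gamma_0(p^2))$ there is a form $f^{\ns}\in S_k(\Gamma_{\ns}(p))$, unique up to a scalar, which generates the same automorphic representation as $f$. In weight two this correspondence underlies Chen's isogeny \cite{Che98}. The pair $(f,f^{\ns})$ is a Hecke eigenform on the disjoint union of the two Cartan curves, whose volumes are asymptotically equal. We show that it has the Gaussian fourth moment.

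\begin{thm}\label{Main}
Fix an even $k\geq 2$. As $p\to\infty$ through the primes, we have
\[\frac12\left(\|f\|_4^4+\|f^{\ns}\|_4^4\right)=2+o(1),\]
uniformly for all newforms $f\in S_k(\Gamma_0(p^2))$ without complex multiplication.
\end{thm}

Each of the two moments is at least $1$, so we obtain the following.

\begin{coro}
For $f$ as above, both $\|f\|_4^4$ and $\|f^{\ns}\|_4^4$ are at most $3+o(1)$. Along any sequence of such forms, Conjecture \ref{conj} holds for $f$ if and only if $\|f^{\ns}\|_4^4\to2$.
\end{coro}

Our method does not separate the two curves. In particular we do not prove Conjecture \ref{conj} on $X_0(p^2)$ alone.

We now outline the proof of Theorem \ref{Main}. Let $X=\SL_2(\BZ)\backslash\CH$, with its hyperbolic probability measure $\nu$. The form $f(z/p)$ generates an irreducible real representation $\tau$ of $\PGL_2(\BF_p)$, of dimension $d\in\{p-1,p,p+1\}$. If $h_1,\dots,h_d\in S_k(\Gamma(p))$ correspond to a real orthonormal basis of $\tau$, put
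\[\rho=\frac{y^k}{d}\sum_{i=1}^d|h_i|^2,\qquad \beta=\frac{y^k}{d}\sum_{i=1}^dh_i^2.\]
Then $\rho$ is a probability density on $X$, and $y^{-k}\beta$ is a cusp form of weight $2k$ and level one. A suitable sum of the two fourth moments can be expressed through these objects of level one. The formula is simplest for twist-minimal forms, and the general case is Theorem \ref{formula}.

\begin{thm}\label{formula1}
Let $p\geq5$ and let $f\in S_k(\Gamma_0(p^2))$ be a newform which is not a twist of a form of lower level. Then
\[\frac{p-1}{2p}\|f\|_4^4+\frac{p+1}{2p}\|f^{\ns}\|_4^4=\frac{p-1}{p+1}\int_X\left(2\rho^2+|\beta|^2\right)d\nu.\]
\end{thm}

To prove this, we view the involutions of $\PGL_2(\BF_p)$ as points of a projective plane. The projection onto the vector fixed by a torus is, up to sign, the average of the involutions on a line. The sum over all tori can then be evaluated by the Plancherel formula for the finite Radon transform. This is modelled on the Wigner function of the finite affine plane \cite{Woo87}. The second ingredient is an equidistribution theorem.

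\begin{thm}\label{QUE}
Under the hypotheses of Theorem \ref{Main}, we have $\rho\to1$ and $|\beta|\to0$ in $L^2(X,\nu)$.
\end{thm}

The theorem of Nelson, Pitale and Saha \cite{NPS14} concerns the projection $z\mapsto z$ from $X_0(p^2)$ to $X$, whereas we need $z\mapsto pz$. Our situation is that of the forms of minimal type of Hu, Nelson and Saha \cite{HNS19}, where the convexity bound just fails. We use the method of Holowinsky and Soundararajan \cite{HS10}, carried over to the level aspect by Nelson \cite{Nel11}. We combine it with a normal families argument as in Guo--Peng \cite{GP26} and a uniform bound in the cusp.

Section \ref{Cartan} introduces $\tau$, $\rho$ and $\beta$ and computes their Fourier expansions. Section \ref{Equi} proves Theorem \ref{QUE}. Section \ref{Explicit} derives the explicit formula from an identity in $\tau$, and Section \ref{Gauss} proves Theorem \ref{Main}. The local statements are proved last: the $p$-adic integrals in Section \ref{Local}, and the identity in $\tau$ in Section \ref{Finite}.

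\section{Newforms on Cartan modular curves}\label{Cartan}
Throughout, $p\geq5$ and $\ell$ denote primes, $e(z)=e^{2\pi iz}$, and implied constants may depend on $k$. Put
\[G=\PGL_2,\qquad \ov G=G(\BF_p),\qquad n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix}.\]
We give $[G]=G(\BQ)\backslash G(\BA)$ its invariant probability measure. Let $K=G(\BZ_p)$ and let $K(1)$ be the kernel of $K\to\ov G$. We write $\eta$ for the Legendre symbol and also for $\eta\circ\det$, and $\St$ for the Steinberg representation. By a torus of $\ov G$ we mean the image of a Cartan subgroup. There are $p(p+1)/2$ split tori, of order $p-1$, and $p(p-1)/2$ non-split tori, of order $p+1$. There are also $p+1$ unipotent subgroups of order $p$, and $U_0$ denotes the upper triangular one.

\subsection{The local representation}
Let $f\in S_k(\Gamma_0(p^2))$ be a newform and $\pi=\otimes\pi_v$ the associated representation of $G(\BA)$. Its normalized Hecke eigenvalues $\lambda(n)$ are real, are bounded by the divisor function, and vanish when $p\mid n$. Since $\pi_p$ has conductor $p^2$ and trivial central character, there are four possibilities (see \cite{Sch02}). In the table, $\chi$ is a unitary character of $\BQ_p^\times$ of conductor $p$.
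\begin{center}
\begin{tabular}{|c|l|l|c|}
\hline
Case&$\pi_p$&$\pi_p^{K(1)}$&$d$\\
\hline
(a)&supercuspidal of depth zero&cuspidal&$p-1$\\
(b)&$\chi\boxplus\chi^{-1}$, $\chi^2$ ramified&principal series&$p+1$\\
(c)&$\St\otimes\chi$, $\chi^2=1$&$\St\otimes\eta$&$p$\\
(d)&$\chi\boxplus\chi^{-1}$, $\chi^2$ unramified&$\eta\oplus(\St\otimes\eta)$&$p$\\
\hline
\end{tabular}
\end{center}
Case (a) is the twist-minimal case. In cases (b) and (c) the form $f$ is a twist of a newform of level $p$, and in case (d) of a form of level one. The conductor of $\Ad f$ is $p^2$ in cases (a)--(c) and $1$ in case (d).

Let $\tau$ be the irreducible constituent of $\pi_p^{K(1)}$ of dimension $d>1$. The character table of $\ov G$ (see \cite{PS83}) shows that
\[m:=\dim\tau^{U_0}=d-p+1,\qquad \dim\tau^T=1\quad\text{for every torus }T.\]
The character of $\tau$ is real and $\tau$ occurs exactly once in the permutation representation on $\ov G/T$. Hence $\tau$ is defined over $\BR$. We write $u\mapsto\bar u$ for the resulting conjugation, $\langle\cdot,\cdot\rangle$ for the Hermitian product, and $(u,u')=\langle u,\bar u'\rangle$ for the invariant symmetric bilinear form. For a subgroup $A\subset\ov G$ let $P_A$ be the orthogonal projection onto $\tau^A$. For each torus $T$ choose a real unit vector $v_T\in\tau^T$.

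\subsection{The vector-valued form}
For $u\in\tau$ let $\varphi_u\in\pi$ be the pure tensor whose component is $u$ at $p$, a fixed lowest weight vector at infinity, and a fixed spherical vector elsewhere. We normalize so that $\int_{[G]}|\varphi_u|^2=\|u\|^2$. For $z=x+iy$ put $F_u(z)=\varphi_u(n(x)a(y))$, with the matrices placed at infinity. Then $y^{-k/2}F_u\in S_k(\Gamma(p))$. Define $F(z)\in\tau$ by $F_u(z)=(F(z),u)$, and set
\[\rho=d^{-1}\|F\|^2,\qquad \beta=d^{-1}(F,F).\]
These are the functions of the introduction, and $|\beta|\leq\rho$. By strong approximation,
\begin{equation}\label{SA}
\int_{[G]}|\varphi_u|^r=\int_X\frac1{|\ov G|}\sum_{\gamma\in\ov G}|F_{\gamma u}(z)|^r\,d\nu(z).
\end{equation}
For a real unit vector $u$, Schur's relations give
\begin{equation}\label{Schur}
\rho=\frac1{|\ov G|}\sum_{\gamma\in\ov G}|F_{\gamma u}|^2,\qquad \beta=\frac1{|\ov G|}\sum_{\gamma\in\ov G}F_{\gamma u}^2.
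\end{equation}
Thus $\rho$ is a function on $X$ with $\int_X\rho\,d\nu=1$, and $y^{-k}\beta\in S_{2k}(\SL_2(\BZ))$.

The translate of the new vector of $\pi_p$ by $a(p)$ is fixed by $K(1)$ and by the diagonal torus. Since $\eta$ is non-trivial on that torus, this vector lies in $\tau$. So for split $T$ the form $\varphi_{v_T}$ is, up to a scalar of modulus one, a translate of the adelic lift of $f$. For non-split $T$ it is the adelic lift of a form on the corresponding group $\Gamma_{\ns}(p)$, and this form is $f^{\ns}$. Let $M_{\spl}(z)$ and $M_{\ns}(z)$ be the averages of $\|P_TF(z)\|^4=|F_{v_T}(z)|^4$ over the split and the non-split tori respectively. By \eqref{SA},
\begin{equation}\label{moments}
\|f\|_4^4=\int_XM_{\spl}\,d\nu,\qquad \|f^{\ns}\|_4^4=\int_XM_{\ns}\,d\nu.
\end{equation}

\subsection{Fourier expansions}
Realize $\pi_p$ in its Kirillov model for the standard unramified additive character. The norm is that of $L^2(\BQ_p^\times)$, where $\BZ_p^\times$ has volume one. Vectors of $\tau$ are supported in $p^{-1}\BZ_p$ and are invariant under $1+p\BZ_p$, and $P_{U_0}$ is multiplication by $1_{\BZ_p}$. The orthogonal complement of $\tau^{U_0}$ has dimension $p-1$, so it has the orthonormal basis
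\[e_r=\sqrt{p-1}\cdot1_{r/p+\BZ_p},\qquad r\in\BF_p^\times.\]
The group $U_0$ acts on the $e_r$ by its distinct non-trivial characters. Hence $\bar e_r=\zeta_re_{-r}$ with $|\zeta_r|=1$. We also fix an orthonormal basis $\mathcal B_0$ of $\tau^{U_0}$ consisting of eigenvectors of $a(\BZ_p^\times)$. Its elements are functions bounded by $1$.

Write $n'$ for the prime-to-$p$ part of $n$. The Whittaker expansion is
\begin{equation}\label{Whit}
F_u(z)=c\sum_{n\geq1}\frac{\lambda(n')}{\sqrt{n'}}\,u(n/p)\left(\frac{ny}p\right)^{k/2}e(nz/p),
\end{equation}
where $c$ does not depend on $u$. Put $\kappa(t)=t^{(k-1)/2}e^{-2\pi t}$, so that $\kappa(t)\ll e^{-t}$, and
\[S_r(z)=\left(\frac yp\right)^{1/2}\sum_{n\equiv r\bmod p}\lambda(n)\kappa(ny/p)e(nx/p).\]
Then $F_{e_r}=c\sqrt{p-1}\,S_r$. For $u\in\mathcal B_0$ only multiples of $p$ occur in \eqref{Whit}, so $F_u(z)\ll_{y_0}|c|$ for $y\geq y_0>0$. Now $d\rho=\sum_u|F_u|^2$ and $d\beta=\sum_uF_uF_{\bar u}$ for any orthonormal basis. Therefore, for $y\geq y_0$,
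\begin{equation}\label{rhobeta}
\begin{aligned}
\rho&=\frac{p-1}{d}|c|^2\sum_{r\in\BF_p^\times}|S_r|^2+O_{y_0}(|c|^2/p),\\
\beta&=\frac{p-1}{d}c^2\sum_{r\in\BF_p^\times}\zeta_rS_rS_{-r}+O_{y_0}(|c|^2/p).
\end{aligned}
\end{equation}

The sum of $|u(y)|^2$ over an orthonormal basis of $\tau$ depends only on $|y|_p$. For $j\geq0$ define
\begin{equation}\label{wj}
w_j=\frac1d\sum_u|u(p^{j-1})|^2,\qquad Z_p(s)=\sum_{j\geq0}w_jp^{(j-1)(1-s)}.
\end{equation}
Then $Z_p(1)=1$, and by Lemma \ref{weights} the series converges for $\Re s>0$. Let $E(z,s)$ be the Eisenstein series of level one. Unfolding and \eqref{Whit} give
\begin{equation}\label{RS}
\int_X\rho(z)E(z,s)\,d\nu=\frac3\pi|c|^2\frac{\Gamma(s+k-1)}{(4\pi)^{s+k-1}}\cdot\frac{\zeta^{(p)}(s)L^{(p)}(s,\Ad f)}{\zeta^{(p)}(2s)}Z_p(s),
\end{equation}
where the superscript removes the Euler factor at $p$. Comparing residues at $s=1$, we find
\begin{equation}\label{c}
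|c|^2\asymp L(1,\Ad f)^{-1}.
\end{equation}

\section{Equidistribution of mass}\label{Equi}
In this section $p$ is large and $f$ has no complex multiplication. Put
\[\Delta=\sum_{\ell<p}\frac{(1-|\lambda(\ell)|)^2}{\ell}.\]
As in \cite{HS10}, we use a sieve bound when $\Delta$ is large and weak subconvexity when it is not.

\subsection{Sums of Hecke eigenvalues}
\begin{lem}\label{Hecke}\
\begin{enumerate}
\item[1.] We have $|c|^2\ll\exp\big(\sum_{\ell<p}(1-\lambda(\ell)^2)/\ell\big)\ll\log p$.
\item[2.] For every $x>0$, we have $|c|^2\sum_{n\leq x}\lambda(n)^2\ll x(1+|\log(x/p)|)^3$.
\item[3.] For a fixed integer $h\neq0$ and fixed $H\geq1$,
\[\frac{|c|^2}{p}\sum_{\substack{n\leq Hp\\ p\nmid n}}\big|\lambda(n)\lambda(|n+hp|)\big|\ll_{h,H}e^{-\Delta}.\]
\end{enumerate}
\end{lem}
\begin{proof}
For the first assertion we follow the refinement of the argument of \cite{HL94} given in \cite[Lemma 2.1]{Zhu26}. The series $D(s)=\zeta(s)L(s,\Ad f)=\sum b(n)n^{-s}$ has non-negative multiplicative coefficients, with $b(\ell)=\lambda(\ell)^2\leq 4$ for $\ell\ne p$. As $f$ is not dihedral, the appendix to \cite{HL94} gives $c_0>0$ such that $L(s,\Ad f)$ has no zero in $[\sigma,1]$, where $\sigma=1-c_0/\log p$. Hence $D(\sigma)<0$. Take $Y=p^{10}$. Mellin inversion, a shift to the critical line and the convexity bound give
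\[\sum_{n\geq1}\frac{b(n)}{n^\sigma}e^{-n/Y}=L(1,\Ad f)\Gamma(1-\sigma)Y^{1-\sigma}+D(\sigma)+O(p^{-1}).\]
Give the weight $b(n)/n$ to each squarefree $n$ composed of primes less than $p$. The total weight is $\Pi=\prod_{\ell<p}(1+\lambda(\ell)^2/\ell)\geq1$, and the mean of $\log n$ is at most $\sum_{\ell<p}4(\log\ell)/\ell\leq5\log p$. So at least half of the weight lies on $n\leq Y$, and the left side above is at least $\Pi/(2e)$. It follows that $\Pi\ll L(1,\Ad f)\log p$. Now use \eqref{c} and Mertens' theorem.

For $x\geq2$, Shiu's theorem \cite{Shi80} gives
\[\sum_{n\leq x}\lambda(n)^2\ll x\exp\Big(\sum_{\ell\leq x}\frac{\lambda(\ell)^2-1}{\ell}\Big).\]
After multiplying by the bound for $|c|^2$, only the primes between $x$ and $p$ remain. Since $|\lambda(\ell)^2-1|\leq3$, they contribute a factor
\[\ll\max\Big(\frac{\log x}{\log p},\frac{\log p}{\log x}\Big)^3\ll(1+|\log(x/p)|)^3.\]
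For $x<2$ the second assertion follows from $|c|^2\ll\log p$.

For the third assertion, apply Henriot's form of the Nair--Tenenbaum inequality \cite{Hen12} to the polynomial $n(n+hp)$. For a multiplicative function bounded by the divisor function, it gives
\[\sum_{\substack{n\leq Hp\\ p\nmid n}}\big|\lambda(n)\lambda(|n+hp|)\big|\ll_{h,H}\frac{p}{(\log p)^2}\exp\Big(2\sum_{\ell<p}\frac{|\lambda(\ell)|}\ell\Big)\prod_{\ell\mid hp}\Big(1+\frac1\ell\Big)^{O(1)}.\]
The last product is $O_h(1)$. Multiply by the bound for $|c|^2$ and note that $(1-\lambda^2)-2+2|\lambda|=-(1-|\lambda|)^2$.
\end{proof}

\begin{prop}\label{cusp}
For $y\geq1/2$ we have $\rho(z)\ll\log^3(2+y)$, uniformly in $p$ and $f$.
\end{prop}
\begin{proof}
Since $\sum_{n\equiv r}e^{-ny/p}\leq(1-e^{-y})^{-1}\ll1$, Cauchy's inequality gives
\[|S_r(z)|^2\ll\frac yp\sum_{n\equiv r\bmod p}\lambda(n)^2e^{-ny/p}.\]
By partial summation and Lemma \ref{Hecke}(2), for every $y>0$ we have
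\begin{equation}\label{partial}
|c|^2\frac yp\sum_{n\geq1}\lambda(n)^2e^{-ny/p}\ll\int_0^\infty t(1+|\log(t/y)|)^3e^{-t}dt\ll(1+|\log y|)^3.
\end{equation}
The error term in \eqref{rhobeta} is $O(p^{-1}\log p)$, and the proposition follows.
\end{proof}

\subsection{Fourier coefficients and periods}
In the next two lemmas $f$ runs through a sequence of forms with $p\to\infty$.

\begin{lem}\label{sieve}
Suppose that $\Delta\to\infty$. Fix $y>0$ and an integer $h\geq1$. Then
\[\int_0^1\rho(x+iy)e(-hx)\,dx\to0,\qquad\int_0^1\beta(x+iy)e(-hx)\,dx\to0.\]
\end{lem}
\begin{proof}
By \eqref{rhobeta}, up to errors $O_y(p^{-1}\log p)$, the two integrals are bounded by constant multiples of
\[|c|^2\frac yp\sum_{n\geq1}|\lambda(n)\lambda(n+hp)|e^{-ny/p}\quad\text{and}\quad|c|^2\frac yp\sum_{n<hp}|\lambda(n)\lambda(hp-n)|.\]
The second expression tends to zero by Lemma \ref{Hecke}(3) with $-h$ in place of $h$. For each fixed $H$, so does the part $n\leq Hp$ of the first. For $n>Hp$, use $|\lambda(n)\lambda(n+hp)|\leq\lambda(n)^2+\lambda(n+hp)^2$ and \eqref{partial} with $y/2$ in place of $y$. This part is $O_{h,y}(e^{-Hy/2})$, and we let $H\to\infty$.
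\end{proof}

\begin{lem}\label{periods}
Suppose that $\Delta$ is bounded. Fix $t\in\BR$, a Hecke--Maass cusp form $g$ of level one, and a Hecke eigenform $g'\in S_{2k}(\SL_2(\BZ))$. Then
\[\int_X\rho\,E(\cdot,\tfrac12+it)\,d\nu\to0,\qquad\int_X\rho\,g\,d\nu\to0,\qquad\int_X\beta\,y^k\ov{g'}\,d\nu\to0.\]
\end{lem}
\begin{proof}
We have $|1-\lambda(\ell)^2|\leq3\big|1-|\lambda(\ell)|\big|$. Lemma \ref{Hecke}(1) and Cauchy's inequality therefore give
\[|c|^2\ll\exp\big(O(\sqrt{\log\log p})\big)\ll(\log p)^{1/10}.\]
Let $\sigma$ be the representation generated by $g$ or $g'$. Soundararajan's theorem \cite[Theorem 1]{Sou10} bounds a central value of analytic conductor $C$ by $C^{1/4}(\log C)^{-1+\varepsilon}$, under a weak Ramanujan hypothesis. As in \cite{Nel11,NPS14}, this hypothesis holds for $\Ad f$ and $\Ad f\times\sigma$, by Deligne's bound for $f$ and Rankin--Selberg theory for the fixed $\sigma$. In cases (a)--(c) we obtain
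\begin{equation}\label{weak}
L(\tfrac12+it,\Ad f)\ll_t\frac{p^{1/2}}{(\log p)^{1/2}},\qquad L(\tfrac12,\Ad f\times\sigma)\ll_\sigma\frac{p}{(\log p)^{1/2}}.
\end{equation}
In case (d) there are finitely many possibilities for $\Ad f$, and both values are bounded. In all cases the Euler factors at $p$ are $\asymp1$, by the Kim--Sarnak bound \cite{Kim03} for $\sigma_p$.

By Proposition \ref{localint}, $Z_p(\frac12+it)\ll p^{-1/2}$. The first limit now follows from \eqref{RS} and \eqref{weak}.

Let $u\in\tau$ be a real unit vector. By \eqref{Schur}, the other two integrals are $\int_{[G]}\varphi_u\ov{\varphi_u}\varphi_g$ and $\int_{[G]}\varphi_u^2\ov{\varphi_{g'}}$, where $\varphi_g$ and $\varphi_{g'}$ are the adelic lifts. Ichino's formula \cite{Ich08} expresses the squared modulus of such a period as a ratio of $L$-values times local integrals of products of three matrix coefficients. Here all data are unramified outside $\{p,\infty\}$, and the integral at infinity is independent of $p$. So the squared modulus of either period is
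\[\ll_\sigma\frac{|L(\frac12,\sigma)L(\frac12,\Ad f\times\sigma)|}{L(1,\Ad f)^2}\,I_p,\]
where, with $K$ of volume one and $\Phi_\sigma$ the spherical function of $\sigma_p$,
\begin{equation}\label{Ip}
I_p=\int_{G(\BQ_p)}|\langle\pi_p(x)u,u\rangle|^2|\Phi_\sigma(x)|\,dx.
\end{equation}
By Proposition \ref{localint} and \eqref{c}, this bound is $O((\log p)^{-3/10})$ in cases (a)--(c) and $O(p^{-3/4})$ in case (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{QUE}]
It is enough to show that every sequence of forms with $p\to\infty$ has a subsequence along which the conclusion holds. By Proposition \ref{cusp} and $\SL_2(\BZ)$-invariance, the functions $\rho$ are locally uniformly bounded on $\CH$. Apply Cauchy's integral formula to the holomorphic vector $d^{-1/2}y^{-k/2}F$. It shows that the first derivatives of $\rho$ and $\beta$ are locally uniformly bounded as well. Passing to a subsequence, we may assume that $\rho\to\rho_\infty$ and $\beta\to\beta_\infty$ locally uniformly, and that $\Delta$ either tends to infinity or is bounded.

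Proposition \ref{cusp} and dominated convergence give $\rho\to\rho_\infty$ and $|\beta|\to|\beta_\infty|$ in $L^2(X,\nu)$. They also give
\[\int_X\rho_\infty\,d\nu=1,\qquad|\beta_\infty|\leq\rho_\infty\ll\log^3(2+y)\quad(y\geq1/2).\]
In particular $y^{-k}\beta_\infty\in S_{2k}(\SL_2(\BZ))$. It remains to show that $\rho_\infty=1$ and $\beta_\infty=0$.

Suppose that $\Delta\to\infty$. By Lemma \ref{sieve}, $\beta_\infty=0$ and the real function $\rho_\infty$ depends only on $y$. The image of the line $\Im z=y$ under $z\mapsto-1/z$ meets every height in $(0,1/y]$. Hence $\rho_\infty$ is constant, and so equals $1$.

Suppose that $\Delta$ is bounded. On the standard fundamental domain, $E(z,\frac12+it)\ll(1+|t|)^{O(1)}y^{1/2}$. So we may pass to the limit in Lemma \ref{periods}. This gives $\beta_\infty=0$, and shows that $\rho_\infty$ is orthogonal to all cusp forms and to all $E(\cdot,\frac12+it)$. An incomplete Eisenstein series is the sum of its mean value and an integral of $E(\cdot,\frac12+it)$ against a rapidly decreasing function of $t$. By Fubini's theorem, $\rho_\infty-1$ is therefore orthogonal to all incomplete Eisenstein series. Together with the cusp forms these span a dense subspace of $L^2(X,\nu)$, so $\rho_\infty=1$.
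\end{proof}

\section{The explicit fourth moment formula}\label{Explicit}
In this section $f$ is any newform in $S_k(\Gamma_0(p^2))$. Put
\[R(z)=\sum_U\|P_UF(z)\|^4,\]
where $U$ runs over the $p+1$ unipotent subgroups of $\ov G$.

\begin{thm}\label{formula}
At every point of $X$ we have
\[\frac{p-1}{2p}M_{\spl}+\frac{p+1}{2p}M_{\ns}=\frac{d^2}{p^2-1}\Big(2\rho^2+\frac{p-1}d|\beta|^2\Big)-\frac{R'}{p^2-1},\]
where $0\leq R'\leq3R$.
\end{thm}
\begin{proof}
From the numbers and orders of the tori,
\[\sum_T|T|^2\|P_TF\|^4=\frac{p(p^2-1)}2\big((p-1)M_{\spl}+(p+1)M_{\ns}\big).\]
Evaluate the left side by Theorem \ref{design}, substitute $\|F\|^2=d\rho$ and $(F,F)=d\beta$, and divide by $p^2(p^2-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula1}]
We are in case (a), so $d=p-1$ and $R=0$. Integrate Theorem \ref{formula} over $X$ and use \eqref{moments}.
\end{proof}

\section{The Gaussian fourth moment}\label{Gauss}
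When $f$ is not twist-minimal we must also show that the unipotent term is negligible.

\begin{lem}\label{unipotent}
There is an absolute constant $\delta>0$ such that $\int_XR\,d\nu\ll p^{2-\delta}$.
\end{lem}
\begin{proof}
As in \eqref{SA},
\[\int_XR\,d\nu=(p+1)\int_{[G]}\Big(\sum_{u\in\mathcal B_0}|\varphi_u|^2\Big)^2\ll p\sum_{u\in\mathcal B_0}\sup|\varphi_u|^2.\]
We use the description of $\mathcal B_0$ in the proof of Lemma \ref{weights}. In cases (b) and (c), a twist of $\varphi_u$ by a Dirichlet character modulo $p$ is the adelic lift of a newform $f_0$ of level $p$, possibly with nebentypus. Blomer and Holowinsky \cite{BH10} proved a power saving for the sup norm of holomorphic newforms of squarefree level and arbitrary character. In our normalization it reads $y^k|f_0(z)|^2\ll p^{1-\delta}$, which is the required bound. In case (d), a quadratic twist of $\varphi_u$ is a combination, with bounded coefficients, of two translates of a normalized eigenform of level one and weight $k$. Hence $\sup|\varphi_u|\ll1$ in that case.
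\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By Theorem \ref{QUE}, $\rho^2\to1$ and $|\beta|^2\to0$ in $L^1(X,\nu)$. By Lemma \ref{unipotent}, $R'/(p^2-1)\to0$ in $L^1(X,\nu)$. Since $d/p\to1$, the right side of Theorem \ref{formula} tends to $2$ in $L^1(X,\nu)$. The functions $M_{\spl}$ and $M_{\ns}$ are non-negative, so their integrals are bounded, and we may replace the weights $(p\mp1)/(2p)$ by $1/2$. Thus
\begin{equation}\label{L1}
\int_X\Big|\frac{M_{\spl}+M_{\ns}}2-2\Big|\,d\nu\to0,
\end{equation}
and the theorem follows from \eqref{moments}.
\end{proof}

\begin{remark}
The functions $M_{\spl}$ and $M_{\ns}$ are the averages of the fourth powers over the fibres of the two Cartan curves above $X$. So \eqref{L1} also gives the Gaussian value for the fourth moment weighted by any bounded measurable function on $X$.
\end{remark}

\section{The local integrals}\label{Local}
Here we estimate the quantities \eqref{wj} and \eqref{Ip}, using only the Kirillov model of $\pi_p$.

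\begin{lem}\label{weights}
In cases (a)--(c) we have $w_j\ll p^{-j}$ for all $j\geq0$. In case (d) we have $w_0\leq1$, $w_1\leq p^{-1}$, and $w_j\ll j^2p^{1-j}$ for $j\geq2$.
\end{lem}
\begin{proof}
We have $w_0=(p-1)/d\leq1$, and for $j\geq1$ only $\mathcal B_0$ contributes to $w_j$. In case (a) this set is empty. The standard formulae for new vectors \cite{Sch02}, applied to twists of $\pi_p$, describe it in the other cases.

In case (b) its elements are multiples of $\chi^{\pm1}(y)|y|_p^{1/2}1_{\BZ_p}(y)$. In case (c) its element is a multiple of $\chi(y)|y|_p1_{\BZ_p}(y)$. These functions are twists of the new vectors of representations of conductor $p$, and they give $w_j\leq2d^{-1}p^{1-j}\ll p^{-j}$.

In case (d), write $\pi_p=\pi_0\otimes\chi_0$, where $\chi_0$ is ramified quadratic and $\pi_0$ is unramified and tempered. Let $W_0$ be the spherical vector of $\pi_0$ with $W_0(1)=1$. It is supported on $\BZ_p$ and satisfies $|W_0(p^i)|\leq(i+1)p^{-i/2}$. The element of $\mathcal B_0$ has the form
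\[u(y)=\chi_0(y)\big(\alpha W_0(y)+\alpha'W_0(y/p)\big).\]
The inequalities $|u(1)|\leq1$ and $|u(p)|\leq1$ give $\alpha,\alpha'\ll1$. Hence $|u(p^i)|^2\ll(i+1)^2p^{1-i}$ for $i\geq1$. Since $w_j=|u(p^{j-1})|^2/p$, the lemma follows.
\end{proof}

\begin{prop}\label{localint}
We have $Z_p(s)\ll p^{-1/2}$ for $\Re s=1/2$. Moreover $I_p\ll p^{-1}$ in cases (a)--(c), and $I_p\ll p^{-3/4}$ in case (d).
\end{prop}
\begin{proof}
The first assertion follows from $|Z_p(s)|\leq\sum_jw_jp^{(j-1)/2}$ and Lemma \ref{weights}.

Let $P_\tau$ be the orthogonal projection of $\pi_p$ onto $\tau$, and let $r\geq0$. By Schur's relations, the mean of $|\langle\pi_p(x)u,u\rangle|^2$ over $x\in Ka(p^r)K$ equals
\[d^{-2}\sum_{u'}\|P_\tau\pi_p(a(p^r))u'\|^2,\]
where $u'$ runs over an orthonormal basis of $\tau$. The function $\pi_p(a(p^r))u'$ is $y\mapsto u'(p^ry)$, and all vectors of $\tau$ are supported in $p^{-1}\BZ_p$. So this mean is at most
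\[d^{-2}\sum_{u'}\int_{p^{r-1}\BZ_p}|u'(y)|^2d^\times y=d^{-1}\sum_{j\geq r}w_j.\]
The double coset has volume at most $2p^r$. By \cite{Kim03}, $\Phi_\sigma(a(p^r))\ll(r+1)p^{-r(1/2-\theta)}$ with $\theta=7/64$. Therefore
\[I_p\ll\frac1p\sum_{r\geq0}(r+1)p^{r(1/2+\theta)}\sum_{j\geq r}w_j.\]
By Lemma \ref{weights}, the sum over $r$ is $O(1)$ in cases (a)--(c) and $O(p^{2\theta})$ in case (d).
\end{proof}

\section{Torus-invariant vectors and involutions}\label{Finite}
Only the finite group $\ov G=\PGL_2(\BF_p)$ appears in this last section. As before, $\tau$ is cuspidal, an irreducible principal series, or $\St\otimes\eta$, and $d=p-1+m$ with $m\in\{0,1,2\}$.

\subsection{The sum of all involutions}
An element of $\ov G$ has order two exactly when it has trace zero. There are $p(p+1)/2$ split involutions and $p(p-1)/2$ non-split ones, so $p^2$ in all. Their sum $\Omega$ is central in the group algebra. The character table gives the scalar by which it acts on each irreducible representation.
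\begin{center}
\begin{tabular}{|l|c|c|c|c|}
\hline
Representation&Dimension&Split involution&Non-split involution&$\Omega$\\
\hline
trivial&$1$&$1$&$1$&$p^2$\\
$\eta$&$1$&$\eta(-1)$&$-\eta(-1)$&$\pm p$\\
$\St$&$p$&$1$&$-1$&$1$\\
$\St\otimes\eta$&$p$&$\eta(-1)$&$\eta(-1)$&$\pm p$\\
principal series&$p+1$&$\pm2$&$0$&$\pm p$\\
cuspidal&$p-1$&$0$&$\pm2$&$\pm p$\\
\hline
\end{tabular}
\end{center}

Write $\tau\otimes\tau=V_1\oplus V_{\St}\oplus V'$, where $V_1$ and $V_{\St}$ are the trivial and Steinberg isotypic parts. We identify tensors with endomorphisms by means of $(\cdot,\cdot)$. Then $V_1$ is spanned by the identity $I$, which is a symmetric tensor. Let $\mathsf s$ be the operator exchanging the two factors.

\begin{lem}\label{swap}
The multiplicity of $\St$ is $m$ in $\tau\otimes\tau$ and $\min(m,1)$ in $\Sym^2\tau$. On $V'$ we have $\Omega=p\,\mathsf s$.
\end{lem}
\begin{proof}
Let $B$ be the Borel subgroup containing $U_0$. The only irreducible representations with a $B$-fixed vector are the trivial one and $\St$, and each has one such line. The restriction of $\tau$ to $B$ is the sum of an irreducible representation of dimension $p-1$ and of $\tau^{U_0}$. The latter is $0$, $\eta$, or $\chi\oplus\chi^{-1}$ with $\chi^2\neq1$. So the $B$-fixed tensors form a space of dimension $1+m$, and the symmetric ones a space of dimension $1+\min(m,1)$. This proves the first assertion.

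The operators $\mathsf s$ and $\Omega$ commute, and
\[\tr(\mathsf s\Omega\mid\tau\otimes\tau)=\sum_\iota\tr\tau(\iota^2)=p^2d.\]
The space $V_1$ contributes $p^2$ to this trace. By the first assertion, $V_{\St}$ contributes $pm(2-m)$. Using $d=p-1+m$, we get
\[\tr(\mathsf s\Omega\mid V')=p^2(d-1)-pm(2-m)=p(d^2-1-mp)=p\dim V'.\]
By the table, all eigenvalues of the self-adjoint operator $\mathsf s\Omega$ on $V'$ are $\pm p$. Hence they all equal $p$.
\end{proof}

Let $Q$ be the orthogonal projection onto $V_{\St}$.

\begin{lem}\label{steinberg}
For every $F\in\tau$ we have $\|Q(F\otimes F)\|^2\leq2\sum_U\|P_UF\|^4$.
\end{lem}
\begin{proof}
We may assume $m\geq1$. The $p+1$ symmetric tensors $A_U=P_U-(m/d)I$ have squared norm $m-m^2/d\geq1/2$. They sum to zero by Schur's lemma, and $\ov G$ permutes them doubly transitively. So they are the vertices of a regular simplex spanning a copy of $\St$. By Lemma \ref{swap}, this copy is $V_{\St}\cap\Sym^2\tau$. It follows that
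\[\sum_U|\langle F\otimes F,A_U\rangle|^2=\frac{p+1}p\Big(m-\frac{m^2}d\Big)\|Q(F\otimes F)\|^2.\]
The numbers $\langle F\otimes F,A_U\rangle$ are the deviations of the numbers $(P_UF,P_UF)$ from their mean. Hence the left side is at most $\sum_U|(P_UF,P_UF)|^2\leq\sum_U\|P_UF\|^4$.
\end{proof}

\subsection{The sum over all tori}
\begin{thm}\label{design}
For every $F\in\tau$,
\[\sum_T|T|^2\|P_TF\|^4=p^2\Big(2\|F\|^4+\frac{p-1}d|(F,F)|^2-R'\Big),\]
where $T$ runs over all tori of $\ov G$ and $0\leq R'\leq3\sum_U\|P_UF\|^4$.
\end{thm}
\begin{proof}
Let $\mathbb P$ be the projective plane of non-zero trace zero matrices over $\BF_p$ up to scalars. Its points are the $p^2$ involutions and the $p+1$ points of the conic $\det x=0$. For $x\in\mathbb P$ put $C_x=\BF_p[x]^\times/\BF_p^\times$. This is a split torus, a non-split torus or a unipotent subgroup, according as $-\det x$ is a non-zero square, a non-square or zero. Each of these subgroups arises from exactly one $x$.

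Trace zero matrices satisfy $xy+yx=\tr(xy)$. So the polar line $x^\perp=\{y:\tr(xy)=0\}$ consists of those which anticommute with $x$, and $x\mapsto x^\perp$ is a bijection from points to lines. As the conic contains no line, $x^\perp$ contains an involution $\iota_0$. The plane underlying $x^\perp$ is then $\BF_p[x]\iota_0$. Hence the involutions on $x^\perp$ form the coset $C_x\iota_0$.

The element $\iota_0$ normalizes $C_x$, and it acts on $\tau^{C_x}$ by a sign. For a torus this holds because that space is a line. For a unipotent subgroup it holds because $\chi(-1)=\chi^{-1}(-1)$. Therefore
\begin{equation}\label{line}
\sum_{\iota\in x^\perp}\tau(\iota)=\pm|C_x|\,P_{C_x}.
\end{equation}

Define a real function on $\mathbb P$ by $W(\iota)=\langle\tau(\iota)F,F\rangle$ on involutions and $W=0$ on the conic. Each point lies on $p+1$ lines, and two distinct points lie on exactly one. Hence
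\[\sum_{L}\Big(\sum_{x\in L}W(x)\Big)^2=p\sum_xW(x)^2+\Big(\sum_xW(x)\Big)^2,\]
where $L$ runs over all lines. By \eqref{line}, the left side equals
\[\sum_T|T|^2\|P_TF\|^4+p^2\sum_U\|P_UF\|^4.\]
On the right side, $\sum_xW(x)=\langle\Omega F,F\rangle=\pm p\|F\|^2$ by the table. The tensor $F\otimes F$ is symmetric, and its projection to $V_1$ has squared norm $|(F,F)|^2/d$. So Lemma \ref{swap} and the table give
\begin{align*}
\sum_xW(x)^2&=\langle\Omega(F\otimes F),F\otimes F\rangle\\
&=p\|F\|^4+(p^2-p)\frac{|(F,F)|^2}d-(p-1)\|Q(F\otimes F)\|^2.
\end{align*}
This proves the identity with
\[R'=\sum_U\|P_UF\|^4+\frac{p-1}p\|Q(F\otimes F)\|^2,\]
and Lemma \ref{steinberg} gives the bound for $R'$.
\end{proof}

\begin{remark}
For cuspidal $\tau$ and real $F$ the theorem reads $\sum_T|T|^2(F,v_T)^4=3p^2\|F\|^4$. In other words, the vectors $\pm v_T$ with weights $|T|^2$ form a weighted spherical $5$-design in $\BR^{p-1}$. For example, take $p=5$, $\ov G\simeq S_5$, $\tau$ the standard representation, and $F$ a vertex of the regular simplex on the unit sphere. The split tori contribute $195/4$ and the non-split tori $105/4$, and the total is $75$. So the identity does not hold for each class of tori separately.
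\end{remark}

\end{document}
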